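# The susceptibility of the square-lattice Ising model has a natural boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Guttmann–Enting–Nickel conjecture that the unit circle is a natural boundary for the zero-field susceptibility of the square-lattice Ising model. The result holds in both phases, for every anisotropy and at every wave vector. We also prove that the susceptibility satisfies no algebraic differential equation. For the individual form factor integrals, we strengthen the smoothness theorem of Tracy and Widom to analyticity and extend it to odd particle numbers. The main tool is a steepest descent estimate that is uniform in the particle number.

## 1. Introduction

### 1.1 Setting

Write the couplings $K_1,K_2>0$ of the model as
$$\sinh 2K_1=as,\qquad \sinh 2K_2=bs,\qquad a,b>0,\quad ab=1 .$$
We fix $a,b$ and vary $s$. The isotropic model is $a=b=1$, and the critical point is $s=1$. Fix $q\in\mathbb R^2$ and put
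$$\chi(s)=\sum_{m\in\mathbb Z^2}e^{iq\cdot m}\big(\langle\sigma_0\sigma_m\rangle-\mathcal M^2\big),$$
where $\mathcal M$ is the spontaneous magnetization. For $q=0$ this is $k_BT$ times the usual susceptibility. We write $\chi_-$ for $s>1$ and $\chi_+$ for $0<s<1$.

Let $W=\mathbb C\setminus[-(a+b),a+b]$. For $z\in W$ and real $\theta$, put
$$x=e^{-i\theta},\qquad w=\frac{z-a\cos\theta}{b},\qquad y+y^{-1}=2w,\quad |y|<1,\qquad R=\tfrac12(y^{-1}-y).$$
For $P=(x,y)$ and $P'=(x',y')$, let
$$H(P,P')=-a^2\,\frac{yy'}{xx'}\Big(\frac{x-x'}{1-yy'}\Big)^2. \tag{1}$$
For $n\ge1$ and $m=(M,N)\in\mathbb Z^2$, define
$$f_n(m;z)=\frac1{n!}\int_{[-\pi,\pi]^n}\prod_{j<l}H(P_j,P_l)\prod_{j=1}^n x_j^My_j^{|N|}\frac{d\theta_j}{2\pi bR_j},\qquad X_n(z)=\sum_m e^{iq\cdot m}f_n(m;z). \tag{2}$$

The only fact about the Ising model that we use is the classical form factor expansion [WMTB, PT, Y]:
$$\chi_-=(1-s^{-4})^{1/4}\sum_{n\ge2\text{ even}}X_n(z),\qquad \chi_+=s^{-1}(1-s^4)^{1/4}\sum_{n\text{ odd}}X_n(z), \tag{3}$$
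where
$$z=z(s)=(s+s^{-1})\sqrt{1+(a-b)^2(s+s^{-1})^{-2}}.$$
Equivalently, $\langle\sigma_0\sigma_m\rangle-\mathcal M^2$ is given by (3) with $f_n(m;z)$ in place of $X_n(z)$. Our normalization is that of [ONGP, (1.9), (1.10), (3.13)–(3.20)], with $\cot\alpha=a$.

The function $z(s)$ is holomorphic with values in $W$ when $s\neq0$ lies off the unit circle $\mathbb T$ and off the two segments $\pm i[\min(a,b),\max(a,b)]$. By Lemma 5 below, (3) continues $\chi_-$ to the part of this set outside $\mathbb T$, and $\chi_+$ to the part inside. In the isotropic case $z=s+s^{-1}$ and the segments reduce to $\pm i$.

Near each point of $\mathbb T\setminus\{\pm1,\pm i\}$, the map $z(s)$ is biholomorphic and the prefactors in (3) are holomorphic and nonzero. The image of $\mathbb T\setminus\{\pm1,\pm i\}$ is
$$I=\{E\in\mathbb R:\ |a-b|<|E|<a+b\}.$$

For $p=(\theta,\phi)$, put
$$Z(p)=a\cos\theta+b\cos\phi,\qquad \kappa(p)=a\sin^2\theta\cos\phi+b\sin^2\phi\cos\theta,$$
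$$\mathcal N_n(E)=\{p\in(-\pi,\pi]^2:\ Z(p)=E,\ \ np\in q+2\pi\mathbb Z^2\}.$$
We call $E$ a *Nickel point of order $n$* if $\mathcal N_n(E)\ne\emptyset$. For $a=b=1$ and $q=0$, this says that $\operatorname{Re}s$ is the average of the real parts of two $n$th roots of unity.

### 1.2 Previous results

Guttmann and Enting [GE] conjectured a natural boundary from series data. Nickel [N] found the points just defined. He also computed, by a local analysis of the integrals, the exponents and amplitudes of the corresponding singularities of $X_n$. Orrick, Nickel, Guttmann and Perk [ONGP] located these points for the anisotropic model and proved that each $X_n$ is D-finite. As these authors note, this does not prove a natural boundary, because the singularities might cancel in the infinite sum (3).

Tracy and Widom [TW2] proved, for $a=b=1$, $q=0$ and even $n$, that the $n$th term is $C^\infty$ up to $\mathbb T$ except at the Nickel points of order $n$. Their estimates are not uniform in $n$. They proved a natural boundary for the simpler *diagonal* susceptibility at low temperature [TW1], and for related sums of Toeplitz determinants [TW3].

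Guttmann, Jensen, Maillard and Pantone [GJMP] asked whether $\chi$ is differentially algebraic. Differential transcendence has recently been proved for the free energy and magnetization in nonzero field [LT], and for anisotropic three-dimensional free energies [LLQS]. Both papers still describe the natural boundary of $\chi$ as conjectural.

### 1.3 Results

All statements hold for every $a>0$ and every $q\in\mathbb R^2$.

**Theorem 1.**

1. *Neither $\chi_-$ nor $\chi_+$ can be continued meromorphically across any arc of $\mathbb T$.*
2. *The functions $\chi_-(s)$ and $\chi_+(1/s)$, together with all their derivatives, are algebraically independent over $\mathbb C(s)$. In particular, neither $\chi_-$ nor $\chi_+$ is D-finite or satisfies any algebraic differential equation.*

To describe the singularities, put
$$\alpha_n=\frac{n^2-3}2,\qquad c_n=(2\pi)^{-n/2}\,2^{-n(n-1)}\prod_{j=1}^{n-1}j!,$$
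$$A_n(E)=\sqrt{2\pi}\,c_n\,n^{n^2/2-2}\sum_{p\in\mathcal N_n(E)}|\kappa(p)|^{-(n^2-1)/2}.$$
We will see that $\kappa(p)\neq0$ when $Z(p)\in I$. Thus $0<A_n(E)<\infty$ at every Nickel point $E\in I$ of order $n$. Throughout, $k\ge0$ is an integer.

**Theorem 2.** *Let $n\ge1$ and $E\in I$.*

1. *If $\mathcal N_n(E)=\emptyset$, then $X_n$ continues analytically across $E$ from either side.*
2. *Otherwise, for every $k>\alpha_n$,*
$$|X_n^{(k)}(E\pm i\varepsilon)|\sim A_n(E)\,\Gamma(k-\alpha_n)\,\varepsilon^{\alpha_n-k}\qquad(\varepsilon\downarrow0).$$

**Theorem 3 (no cancellation).** *Let $\mathcal S$ be any set of positive integers, let $X_{\mathcal S}=\sum_{n\in\mathcal S}X_n$, and let $E\in I$. Let $\nu$ be the least $n\in\mathcal S$ with $\mathcal N_n(E)\neq\emptyset$, or $\nu=\infty$ if there is none.*

1. *If $2k+4<\nu^2$, then $X_{\mathcal S}^{(k)}$ is bounded on $D\setminus\mathbb R$ for some disc $D$ centred at $E$.*
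2. *If $\nu<\infty$ and $k>\alpha_\nu$, then*
$$|X_{\mathcal S}^{(k)}(E\pm i\varepsilon)|\sim A_\nu(E)\,\Gamma(k-\alpha_\nu)\,\varepsilon^{\alpha_\nu-k}\qquad(\varepsilon\downarrow0).$$

For example, take the usual isotropic $\chi_-$ at $s=e^{i\pi/3}$. There $E=1$ and $\nu=4$, so the seventh derivative diverges like $\varepsilon^{-1/2}$.

Theorems 1 and 3 are new already for $a=b=1$ and $q=0$. Theorem 2(2) confirms Nickel's local computation; compare [ONGP, (3.26), (3.27)].

Theorem 2(1) strengthens the theorem of [TW2]. Their integral is a constant multiple of $X_n-f_n(0;\cdot)$, and Proposition 7 shows that $f_n(0;\cdot)$ continues across $I$. The four points $s=\pm1,\pm i$ are Nickel points in their setting. We do not study the local behaviour at those four points.

As in [TW1], we show that the first singular term dominates all the others. The new step is to estimate $f_n(m;z)$ before summing over $m$, on a contour that depends on the direction of $m$ but not on $n$. On that contour $H$ stays bounded and each particle contributes a factor $|m|^{-1/2}$, while each $z$-derivative costs only a factor $n|m|$. Hence only finitely many $n$ can make a given derivative of $\chi$ unbounded.

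For a disc $D$ centred on the real axis, we write $D^+=D\cap\{\operatorname{Im}z>0\}$.

## 2. Algebraic preliminaries

The points $P=(x,y)$ lie on the curve
$$\mathcal E_z=\{(x,y)\in(\mathbb C^*)^2:\ a(x+x^{-1})+b(y+y^{-1})=2z\}.$$
For $z\ne\pm a\pm b$, it is smooth and connected, being a double cover of $\mathbb C^*$ with four simple branch points. It is a compact Riemann surface with finitely many punctures. At each puncture, each of $x,y$ tends to $0$ or $\infty$.

Subtracting the equations of two points of $\mathcal E_z$ gives
$$\frac{y-y'}{1-xx'}=-a^2\,\frac{yy'}{xx'}\,\frac{x-x'}{1-yy'}.$$
Therefore
$$H(P,P')=\frac{(x-x')(y-y')}{(1-xx')(1-yy')}. \tag{4}$$

**Lemma 4.** *Let $z\neq\pm a\pm b$, $B\ge1$ and $P_1,\dots,P_n\in\mathcal E_z$. Suppose that $y_jy_l\ne1$ and $|H(P_j,P_l)|\le B$ for $j\neq l$. Then*
$$\Big|\prod_{j<l}H(P_j,P_l)\Big|\le n^{n/2}B^{2n}.$$

*Proof.* Choose square roots of the $y_j/x_j$, and define an antisymmetric matrix by
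$$h_{jl}=ia\sqrt{y_j/x_j}\,\sqrt{y_l/x_l}\;\frac{x_j-x_l}{1-y_jy_l},\qquad h_{jj}=0.$$
Thus $h_{jl}^2=H(P_j,P_l)$. For even $n$ we have the identity of Palmer and Tracy [PT],
$$\det(h_{jl})=\prod_{j<l}H(P_j,P_l). \tag{5}$$
Since we need it at complex points, we include a proof.

The ratio of the two sides is $Q_n=(\operatorname{Pf}h/\prod_{j<l}h_{jl})^2$, a symmetric meromorphic function on $\mathcal E_z^n$. Write $P^*=(1/x,1/y)$. By (4), for generic $P'$ the function $H(\cdot,P')$ has a double zero at $P'$, a double pole at $P'^*$, and no other zeros or poles. It has finite nonzero limits at the punctures. Also $H(P^*,P')H(P,P')=1$.

Fix generic $P_2,\dots,P_n$. Locally in $P_1$, the Pfaffian vanishes at each $P_l$ and has at most simple poles, located at the $P_l^*$. So $Q_n$ is holomorphic and bounded in $P_1$, hence constant in $P_1$. By symmetry it is constant. Letting $P_1\to P_2^*$ gives $Q_n=Q_{n-2}$, and $Q_2=1$. This proves (5).

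For even $n$, Hadamard's inequality now bounds the product by $(nB)^{n/2}$. For odd $n$, apply this to the first $n-1$ points and bound the remaining factors by $B^{n-1}$. ∎

**Lemma 5.** *The function $f_n(M,N;z)$ is even in $M$ and in $N$, and is unchanged under $(M,a)\leftrightarrow(N,b)$. Moreover,*
$$f_n(m;\bar z)=\overline{f_n(m;z)},\qquad f_n(m;-z)=(-1)^{n(M+N+1)}f_n(m;z). \tag{6}$$
*The series $\sum_{n,m}|f_n(m;z)|$ converges locally uniformly on $W$.*

*Proof.* Evenness and (6) follow from the substitutions $\theta_j\to-\theta_j$ and $\theta_j\to\theta_j+\pi$.

For the exchange symmetry we use the representation of [TW2, Appendix A]. For large real $z$ and $M,N\ge0$,
$$f_n=\frac1{n!}\oint\prod_{j<l}\frac{(x_j-x_l)(y_j-y_l)}{(1-x_jx_l)(1-y_jy_l)}\prod_j\frac{x_j^My_j^N}{z-\frac a2(x_j+x_j^{-1})-\frac b2(y_j+y_j^{-1})}\,\frac{dx_j\,dy_j}{(2\pi i)^2x_jy_j}, \tag{7}$$
where all variables run over the circle of radius $1/2$.

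To check (7), take the residue in each $y_j$ at its only pole inside that circle, the small root of $y+y^{-1}=2w$. This produces the factor $1/(bR_j)$. Then use (4) and (1) to move the $x_j$ to the unit circle. Formula (7) is symmetric, and the symmetry extends to $W$ by analyticity.

On a compact subset of $W$ we have $|y|\le r<1$, and $H$ and $1/R$ are bounded. Lemma 4 gives $|f_n|\le n^{n/2}C^nr^{n|N|}/n!$. By the exchange symmetry, such a bound also holds with $|M|$ in place of $|N|$. These two bounds give the convergence. ∎

## 3. The real curve

In Sections 3 and 4 we fix $E$ with $|a-b|<E<a+b$. Let
$$F_E=\{p\in[-\pi,\pi]^2: Z(p)=E\},\qquad v(p)=-\nabla Z(p)=(a\sin\theta,\ b\sin\phi).$$
Define $\theta_0\in(0,\pi)$ by $a\cos\theta_0=E-b$. Then $F_E$ lies in the open square and is the union of the two graphs $\pm\phi(\theta)$, where
$$\phi(\theta)=\arccos\frac{E-a\cos\theta}b,\qquad|\theta|\le\theta_0 .$$

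**Lemma 6.** *We have $\kappa>0$ on $F_E$.*

*Proof.* Put $A=\cos\theta$ and $B=\cos\phi$, so that $\kappa=a(1-A^2)B+b(1-B^2)A$.

If $A,B\ge0$, then $\kappa>0$ unless $A=B=0$ or $A=B=1$. Both cases are excluded, because $0<E<a+b$.

Suppose $A<0$. Then $B>-A$, since otherwise $E\le(b-a)|A|\le|a-b|$. Hence
$$(1-A)B>-A(1+B)>0.$$
Also, $E>b-a$ gives $a(1+A)>b(1-B)\ge0$. Multiplying these two inequalities gives $\kappa>0$. The case $B<0$ is symmetric. ∎

Parametrize $F_E$ by the flow $\dot p=(b\sin\phi,-a\sin\theta)$. Direct computation, using $ab=1$, gives
$$v\cdot\dot p=0,\qquad \dot v\cdot\dot p=\kappa,\qquad\det(v,\dot v)=-\kappa, \tag{8}$$
and, on the upper graph,
$$\phi'=-\frac{a\sin\theta}{b\sin\phi},\qquad\phi''=-\frac{\kappa}{(b\sin\phi)^3}. \tag{9}$$
Thus $F_E$ is a smooth simple closed curve with nowhere vanishing curvature. It is therefore strictly convex, with outward normal $v$.

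It follows that, for $\xi\in\mathbb R^2\setminus\{0\}$ and $z=E$, the equations
$$Z(p)=z,\qquad \lambda\,v(p)=\xi$$
have a unique solution with $p\in F_E$ and $\lambda>0$. Their Jacobian in $(p,\lambda)$ is $\lambda\kappa\ne0$. So the solution extends to functions $p(\xi,z)$ and $\lambda(\xi,z)$ that are smooth in $\xi$ and holomorphic for $z$ in a disc about $E$. They are real for real $z$, and homogeneous in $\xi$ of degrees $0$ and $1$ respectively.

Define $\rho(\xi,z)=\xi\cdot p(\xi,z)$, with $\rho(0,z)=0$. Since $\xi\cdot dp=-\lambda\,dz$,
$$\nabla_\xi\rho=p,\qquad\partial_z\rho=-\lambda. \tag{10}$$
For $z=E'+i\varepsilon$ in a small enough disc, with $E'$ and $\varepsilon$ real, we obtain
$$e^{-in\rho(\xi,z)}=e^{-in\rho(\xi,E')}\,e^{-n\varepsilon\Lambda},\qquad\Lambda=\int_0^1\lambda(\xi,E'+it\varepsilon)\,dt,\qquad\operatorname{Re}\Lambda\ge c|\xi|, \tag{11}$$
with a constant $c>0$.

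## 4. Steepest descent, uniformly in the particle number

**Proposition 7.** *There are a disc $D$ centred at $E$ and a constant $C$, both independent of $n$ and $m$, such that every $f_n(m;\cdot)$ continues holomorphically from $D^+$ to $D$. The functions*
$$g_n(m,z)=e^{in\rho(m,z)}f_n(m;z),$$
*formed with these continuations, satisfy*
$$|g_n(m,z)|\le\frac{n^{n/2}}{n!}\,C^n(1+|m|)^{-n/2}\qquad(z\in D). \tag{12}$$
*For each fixed $n$ and $J$, uniformly for $z\in D$ and $m\neq0$,*
$$g_n(m,z)=\sum_{j=0}^{J-1}g_{n,j}(m,z)+O\big(|m|^{-n^2/2-J}\big). \tag{13}$$
*Here $g_{n,j}(\xi,z)$ is smooth for $\xi\ne0$, holomorphic in $z$, and homogeneous in $\xi$ of degree $-n^2/2-j$. The leading coefficient is*
$$g_{n,0}=c_n\,e^{-i\pi n^2/4}\,\big(\lambda\,\kappa(p)\big)^{-n^2/2}. \tag{14}$$

*Proof.* **Step 1: a domain on which $H$ has no poles.** Let
$$\Sigma=\{\theta\in\mathbb C/2\pi\mathbb Z:\ |\operatorname{Im}\theta|<\eta\}.$$
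Take $\eta$ small, and then $D$ small. Then $w\ne-1$ on $\Sigma\times D$. The function $w-1$ has exactly two zeros $\pm\theta_0(z)$ in $\Sigma$, both simple, and $\theta_0(E)=\theta_0$.

Let $\Omega_z$ be $\Sigma$ with the following two slits removed:
$$\theta_0(z)-i[0,\infty)\qquad\text{and}\qquad-\theta_0(z)+i[0,\infty).$$
This is an annulus, invariant under $\theta\to-\theta$. If $z\in D^+$, then $\operatorname{Im}\theta_0(z)<0$, so $\Omega_z$ contains the real circle.

The set $\Omega=\{(\theta,z):z\in D,\ \theta\in\Omega_z\}$ is homeomorphic to an annulus times a disc. Its fundamental group is generated by the real circle over any $z\in D^+$, and $w^2-1$ does not vanish on it. Therefore $R$ extends from real $\theta$ and $z\in D^+$ to a single-valued holomorphic square root of $w^2-1$ on $\Omega$. This also extends $y=w-R$. Both functions are even in $\theta$, by the identity theorem.

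For $\theta,\theta'\in\Omega_z$ we have
$$y(\theta,z)\,y(\theta',z)\neq1 .$$
Indeed, equality would give $w=w'$, hence $\theta'=\pm\theta$. Evenness would then give $y=y'=\pm1$, contradicting $w^2\neq1$. So, by (1), $H$ is holomorphic on $\Omega_z\times\Omega_z$.

By Cauchy's theorem in one variable at a time, we may replace the real circle in (2) by any loop in $\Omega_z$ that winds once around the cylinder in the same direction. The resulting integral is defined and holomorphic for all $z\in D$. This is the required continuation. Using one fixed loop and Lemma 4, and shrinking $D$, we get (12) for $m=0$.

**Step 2: a descent loop at $z=E$.** For real $\theta$, let $z\to E$ from $D^+$. Using
$$\operatorname{Im}w=\tfrac12\big(1-|y|^{-2}\big)\operatorname{Im}y, \tag{15}$$
we find that $y=e^{-i\phi(\theta)}$ for $|\theta|<\theta_0$, and that $0<y<1$ for $\theta_0<|\theta|\le\pi$.

Fix $\tau_0\in\mathbb R$, and put
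$$\Psi(\theta)=\tau_0\theta+\phi(\theta),\qquad G(\theta)=\tau_0\operatorname{Im}\theta+\log|y(\theta,E)|.$$
Near the interval $(-\theta_0,\theta_0)$ we have $G=\operatorname{Im}\Psi$. By (9), $\Psi''<0$ on this interval, and $\Psi'$ runs from $+\infty$ to $-\infty$. Let $\theta_*$ be its unique zero.

We claim that, for small $\delta>0$,
$$G(t+iu)<0\qquad\text{if }\ \theta_*<t\le\pi,\quad 0<u\le\min(\delta,\,t-\theta_*). \tag{16}$$
There are three regions to check.

*Near $\theta_0$.* On the rectangle $0<t<\pi$, $0<u<\eta$, we have $\operatorname{Im}w=(a/b)\sin t\sinh u>0$. By (15), $|y|\ne1$ there. Since $|y|<1$ near $(\theta_0,\pi)$, we have $|y|<1$ on the whole rectangle.

As $t+iu\to\theta_0$ in the rectangle, $y\to1$, so $\operatorname{Im}y\to0$. Then (15) forces $(|y|^{-2}-1)/u\to+\infty$, and hence $G/u\to-\infty$. This proves (16) for $|t-\theta_0|\le\eta'$, with some small $\eta'>0$.

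*To the right.* For $\theta_0+\eta'\le t\le\pi$ we have $G(t)<0$. Here (16) follows by continuity.

*To the left.* For $\theta_*<t\le\theta_0-\eta'$, Taylor's formula gives
$$G(t+iu)=u\Psi'(t)+O(u^3)\le-cu(t-\theta_*)+O(u^3),$$
which is negative in the range (16) when $\delta$ is small. This proves the claim.

The symmetry $(\theta,\tau_0)\to(-\theta,-\tau_0)$ gives the analogous statement to the left of $\theta_*$, below the real axis. Let $\mathcal C_0$ be the polygon with successive vertices
$$-\pi-i\delta,\qquad\theta_*-(1+i)\delta,\qquad\theta_*+(1+i)\delta,\qquad\pi+i\delta,\qquad\pi-i\delta .$$
For small $\delta$, it is a loop in $\Omega_E$ winding once around the cylinder. We have $G(\theta_*)=0$, and $G<0$ on the rest of $\mathcal C_0$. On the last side this holds because $G(\pi)<0$.

**Step 3: perturbation and the uniform bound.** Let $\tau$ be real and near $\tau_0$, and let $z$ be complex and near $E$. The function $\Psi=\tau\theta+\phi(\theta,z)$ has a nondegenerate critical point $\theta_*(\tau,z)$ near $\theta_*$.

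Let $m=(M,N)$ with $N>0$ and $M/N=\tau$. By (9), the critical point equation says that $v$ is parallel to $m$. So the critical point corresponds to $p(m,z)$, and
$$N\Psi(\theta_*(\tau,z))=\rho(m,z).$$

Translate $\mathcal C_0$ by $\theta_*(\tau,z)-\theta_*$, and call the result $\mathcal C$. For $(\tau,z)$ close to $(\tau_0,E)$, the sets $\mathcal C\times\{z\}$ stay in a compact subset of $\Omega$. By Step 1, $H$ is uniformly bounded on $\mathcal C\times\mathcal C$, and $1/R$ is uniformly bounded on $\mathcal C$.

Parametrize the slanted side of $\mathcal C$ by $\theta=\theta_*(\tau,z)+e^{i\pi/4}u$, with $|u|\le\sqrt2\,\delta$. On this side,
$$e^{i\rho(m,z)}x^My^N=e^{-N\Phi(u)},\qquad\Phi(u)=i\big[\Psi(\theta)-\Psi(\theta_*(\tau,z))\big]=\tfrac12\omega u^2+O(u^3).$$
Here $\omega=\kappa/V^3$ and $V=b\sin\phi$, both evaluated at $p(m,z)$. At $(\tau_0,E)$ they are positive.

Choose $\delta$ small, and then choose the neighbourhood of $(\tau_0,E)$ small. Then $\operatorname{Re}\Phi(u)\ge cu^2$ on the slanted side. On the other sides, Step 2 and compactness give $|e^{i\rho}x^My^N|\le e^{-cN}$. Consequently
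$$\int_{\mathcal C}\big|e^{i\rho(m,z)}x^My^N\big|\,\frac{|d\theta|}{2\pi b|R|}\le C'N^{-1/2}.$$
None of these choices involves $n$. Use $\mathcal C$ for all $n$ variables in (2) and apply Lemma 4. This gives (12) for $m$ in an open cone about the direction $(\tau_0,1)$.

**Step 4: the expansion for fixed $n$.** Up to an error $O(e^{-cN})$, we may restrict every variable to the slanted side. Let $\Delta(u)=\prod_{j<l}(u_j-u_l)$. By (1),
$$g_n=\frac1{n!}\int_{|u_j|\le\sqrt2\delta}\Delta(u)^2\,U(u;\tau,z)\,e^{-N\sum_j\Phi(u_j)}\,du+O(e^{-cN}),$$
where $U$ is analytic.

At the critical point, $d\theta/(2\pi bR)=e^{-i\pi/4}du/(2\pi V)$, and $H/(u-u')^2$ takes the value $-i/(4V^2)$. Therefore
$$U(0;\tau,z)=(2\pi)^{-n}\,2^{-n(n-1)}\,e^{-i\pi n^2/4}\,V^{-n^2}.$$

Put $h=N^{-1/2}$, $u=ht$ and $\tilde\Phi(u)=\Phi(u)/u^2$. The integral becomes
$$h^{n^2}\int_{|t_j|\le\sqrt2\delta/h}\Delta(t)^2\,U(ht)\,\exp\Big(-\sum_jt_j^2\,\tilde\Phi(ht_j)\Big)dt.$$
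Apply Taylor's formula in $h$ to the integrand. Since $\operatorname{Re}\tilde\Phi\ge c$, every $h$-derivative is bounded by a polynomial in $t$ times $e^{-c|t|^2}$, uniformly in $(\tau,z)$. The Taylor coefficients can be integrated over all of $\mathbb R^n$ at an exponentially small cost. Those of odd order are odd in $t$ and integrate to zero.

We obtain a uniform expansion in the powers $N^{-n^2/2-j}$, with coefficients analytic in $(\tau,z)$. This is (13) on the cone. The leading coefficient follows from the Gaussian integral
$$\int_{\mathbb R^n}\Delta(t)^2e^{-\omega|t|^2/2}\,dt=\omega^{-n^2/2}(2\pi)^{n/2}\prod_{j=1}^nj!.$$
Since $N=\lambda V$, we have $N\omega V^2=\lambda\kappa$, which gives (14).

**Step 5: all directions.** The functions $\rho$, $\lambda$ and $\kappa$ have the same reflection and exchange symmetries as $f_n$. By Lemma 5, every direction therefore has a conic neighbourhood, and an associated disc, on which (12)–(14) hold.

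Finitely many of these cones cover $\mathbb R^2\setminus\{0\}$. Take the smallest of the discs, and patch the coefficients $g_{n,j}$ with a smooth partition of unity that is homogeneous of degree zero. ∎

## 5. Summation over the lattice

**Proposition 8.** *Let $E\in I$ and $k\ge0$. In each statement below, $z$ is nonreal and lies in a sufficiently small disc about $E$, and $\varepsilon=|\operatorname{Im}z|$. In (b)–(d), $n$ is fixed and $\mu=k-n^2/2$.*

*(a) The sum $\sum_{n\ge2k+5}\sum_m|\partial_z^kf_n(m;z)|$ is bounded.*

*(b) We have $X_n^{(k)}(z)=O\big(\varepsilon^{-\mu-2}+\log(1/\varepsilon)\big)$. If $\mu<-2$, then $X_n^{(k)}$ is bounded.*

*(c) If $\mathcal N_n(E)=\emptyset$, then $X_n^{(k)}$ is bounded.*

*(d) If $\mathcal N_n(E)\neq\emptyset$ and $k>\alpha_n$, then the asymptotic formula of Theorem 2(2) holds.*

*Proof.* Lemma 5 gives
$$X_n(\bar z)=\overline{X_n(z)},\qquad X_n(-z;q)=(-1)^nX_n\big(z;q+n(\pi,\pi)\big).$$
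The shift $p\to p+(\pi,\pi)$ changes the signs of $Z$ and $\kappa$, and matches the corresponding sets $\mathcal N_n$. Since $q$ is arbitrary, we may assume that $E>0$ and $z=E'+i\varepsilon$ with $\varepsilon>0$. We work in a disc strictly smaller than that of Proposition 7, so that Cauchy's estimates apply to (12) and (13).

**(a)** Differentiate $f_n=e^{-in\rho}g_n$. By (11), $|e^{-in\rho}|\le1$, and every $z$-derivative of $\rho$ is $O(|m|)$. So (12) gives
$$|\partial_z^kf_n(m;z)|\le C_k\,n^k\,\frac{n^{n/2}}{n!}\,C^n\,(1+|m|)^{k-n/2}.$$
For $n\ge2k+5$ the last factor is at most $(1+|m|)^{-5/2}$, which is summable over $\mathbb Z^2$. The sum over $n$ converges because $n!\ge(n/e)^n$.

**(b)** In the same way, (13) gives, for every $J\ge0$,
$$\partial_z^kf_n(m;z)=e^{-in\rho(m,z)}\Big(\sum_{j=0}^{J-1}\beta_j(m,z)+O(|m|^{\mu-J})\Big). \tag{17}$$
Here $\beta_j(\xi,z)$ is smooth and homogeneous in $\xi$ of degree $\mu-j$. By (10), $\beta_0=(in\lambda)^kg_{n,0}$.

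For any real $\sigma$,
$$\sum_{m\ne0}|m|^\sigma e^{-c\varepsilon|m|}=O\big(\varepsilon^{-\sigma-2}+\log(1/\varepsilon)\big), \tag{18}$$
and this sum is bounded if $\sigma<-2$. Now (b) follows from (11) and from (17) with $J=0$.

**(c)** Let $\beta$ be one of the $\beta_j$. Choose a smooth function $\zeta(\xi)$ that vanishes near $0$ and equals $1$ for $|\xi|\ge1$. Put $\mathcal B_z=\zeta\beta e^{-n\varepsilon\Lambda}$.

For $\varepsilon>0$, this is a Schwartz function of $\xi$. Its $\xi$-derivatives of order $l$ are $O((1+|\xi|)^{\mu-l})$ *uniformly in $z$*, because powers of $\varepsilon|\xi|$ are absorbed by $e^{-c\varepsilon|\xi|}$. Poisson summation gives
$$\sum_{m\ne0}e^{iq\cdot m-in\rho(m,z)}\beta(m,z)=\sum_{\ell\in q+2\pi\mathbb Z^2}T_\ell,\qquad T_\ell=\int_{\mathbb R^2}e^{i\psi_\ell(\xi)}\mathcal B_z(\xi)\,d\xi, \tag{19}$$
where
$$\psi_\ell(\xi)=\ell\cdot\xi-n\rho(\xi,E'),\qquad\nabla\psi_\ell=\ell-np(\xi,E').$$

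Call $\ell$ *resonant* if $\ell/n\in F_E$. The resonant $\ell$ are exactly the points $np_*$ with $p_*\in\mathcal N_n(E)$.

The set $nF_E$ is compact and $q+2\pi\mathbb Z^2$ is discrete. Hence, for $E'$ near $E$, all nonresonant $\ell$ satisfy
$$|\nabla\psi_\ell|\ge c(1+|\ell|).$$
For such $\ell$, the derivatives of order $l$ of the vector field $\nabla\psi_\ell/|\nabla\psi_\ell|^2$ are $O((1+|\ell|)^{-1}|\xi|^{-l})$. Integrating by parts $L$ times with this field gives
$$|T_\ell|\le C_L(1+|\ell|)^{-L}\int_{\mathbb R^2}(1+|\xi|)^{\mu-L}\,d\xi .$$
Take $L>\max(2,\mu+2)$. Then *the nonresonant terms of (19) have a uniformly bounded sum.*

If $\mathcal N_n(E)=\emptyset$, there are no resonant terms. Taking $J>\mu+2$ in (17) makes the remainder absolutely summable, uniformly in $z$. This proves (c).

**(d)** Now $E'=E$ and $\mu+\frac32=k-\alpha_n>0$. Use (17) with $J=1$. By (18), the remainder contributes $o(\varepsilon^{-\mu-3/2})$. So it remains to evaluate the resonant terms of (19) with $\beta=\beta_0$.

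Let $\ell=np_*$. Since $\mu>-2$, removing the cutoff $\zeta$ changes $T_\ell$ by $O(1)$. Parametrize $F_E$ by the flow $p(t)$ of Section 3, with $p(0)=p_*$ and with $t$ ranging over one period centred at $0$. Write $\xi=r\,v(p(t))$ with $r>0$. By (8), $d\xi=r\kappa\,dr\,dt$, and
$$\psi_\ell(\xi)=-nr\,\gamma(t),\qquad\gamma(t)=v(p(t))\cdot(p(t)-p_*).$$
Put $\kappa_*=\kappa(p_*)$. By (8), $\gamma(t)=\frac12\kappa_*t^2+O(t^3)$. Strict convexity then gives $\gamma(t)\ge ct^2$ on the whole period.

Integrating over $r$, we get
$$T_\ell=\frac{\Gamma(\mu+2)}{n^{\mu+2}}\int\frac{\kappa(p(t))\,\beta_0\big(v(p(t)),z\big)}{\big(i\gamma(t)+\varepsilon\Lambda\big)^{\mu+2}}\,dt+O(1).$$
Here $\Lambda$ is evaluated at $\xi=v(p(t))$, so $\Lambda=1+O(\varepsilon)$. In particular, $|i\gamma+\varepsilon\Lambda|\ge c(t^2+\varepsilon)$.

Substitute $t=\sqrt\varepsilon\,u$. Since $\mu+2>\frac12$, dominated convergence applies. We have
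$$\int_{\mathbb R}\Big(1+\frac{i\kappa_*u^2}2\Big)^{-\mu-2}du=e^{-i\pi/4}\sqrt{\frac{2\pi}{\kappa_*}}\;\frac{\Gamma(\mu+3/2)}{\Gamma(\mu+2)},$$
and, by (14),
$$\beta_0(v(p_*),E)=(in)^kc_n\,e^{-i\pi n^2/4}\,\kappa_*^{-n^2/2}.$$
Because every $\kappa_*$ is positive, all the resonant terms have the same leading phase. Summing over $p_*$ gives
$$X_n^{(k)}(E+i\varepsilon)=\Big(i^ke^{-i\pi(n^2+1)/4}A_n(E)\,\Gamma(k-\alpha_n)+o(1)\Big)\varepsilon^{\alpha_n-k}.$$
This proves (d), and with it Theorem 2(2). ∎

## 6. The full susceptibility

### Proof of Theorem 3

By Lemma 5, we may differentiate $X_{\mathcal S}$ term by term on $W$. By Proposition 8(a), the terms with $n\ge2k+5$ have a bounded sum near $E$. Only finitely many terms remain. Those with $n<\nu$ are bounded, by Proposition 8(c).

If $2k+4<\nu^2$, then every $n\ge\nu$ has $k-n^2/2<-2$. These terms are bounded by Proposition 8(b), which proves part 1.

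Now let $k>\alpha_\nu$. Then $2k+5>\nu^2+2$, so $n=\nu$ is among the remaining terms. For $n>\nu$ we have $n^2/2-2\ge\alpha_\nu+1$. Proposition 8(b) therefore gives
$$X_n^{(k)}(E\pm i\varepsilon)=O\big(\varepsilon^{\alpha_\nu-k+1}+\log(1/\varepsilon)\big)=o(\varepsilon^{\alpha_\nu-k}).$$
The term $n=\nu$ dominates, and Proposition 8(d) gives part 2. ∎

### Proof of Theorem 1(1)

The solutions of $np\in q+2\pi\mathbb Z^2$ form a grid of mesh $2\pi/n$. The function $Z$ is continuous, with range $[-(a+b),a+b]$. Hence the Nickel points of even order are dense in $I$, and so are those of odd order.

By Theorem 3(2), each of the two sums in (3) has an unbounded derivative, from either side, at a dense set of points of $I$. The prefactors in (3) are locally holomorphic and nonzero, and $z(s)$ is locally biholomorphic. So $\chi_-$ and $\chi_+$ are each singular at a dense subset of $\mathbb T$. A meromorphic continuation across an arc would have only isolated singularities on that arc, so none exists. ∎

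### Proof of Theorem 1(2)

We combine Theorem 3 with the standard separant argument of differential algebra. Let $Y_1,Y_2$ be the two sums in (3), as functions of $z$.

Suppose there is an algebraic relation. Note that $z(1/s)=z(s)$. Work near a point of $\mathbb T$ in the open first quadrant. There the derivatives of $\chi_-(s)$ and $\chi_+(1/s)$ are related to those of $Y_1$ and $Y_2$ by an invertible triangular linear map with holomorphic coefficients.

We therefore obtain a disc $D$ with $D\cap\mathbb R\subset I$, centred on the real axis, and a nonzero polynomial $\mathcal P$ with coefficients holomorphic on $D$, such that
$$\mathcal P\big(z;\,Y_1,Y_1',\dots;\,Y_2,Y_2',\dots\big)=0\qquad\text{on }D^+. \tag{20}$$
Choose such a $\mathcal P$ of least total degree. This degree is positive.

For each $Y_j$ that occurs in $\mathcal P$, let $r_j$ be the highest order of derivative that occurs. Let $S_j(z)$ be $\partial\mathcal P/\partial Y_j^{(r_j)}$, evaluated on our functions. By minimality, $S_j\not\equiv0$. Put $r=\max r_j$.

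The Nickel points of all orders form a countable set. Apply Theorem 3(1) at a real point of $D$ outside this set. We obtain a smaller disc, on whose upper half all derivatives of $Y_1$ and $Y_2$ up to order $r+1$ are bounded. The derivatives up to order $r$ are then Lipschitz, so they and the $S_j$ extend continuously to the real diameter.

By Schwarz reflection, $\prod_jS_j$ cannot vanish on the whole diameter. Also, there are only finitely many Nickel points of order at most $r+1$. So there is a still smaller disc $D_1$, centred on the real axis, such that:

- $|S_j|\ge c>0$ on $D_1^+$, for each $Y_j$ that occurs;
- $D_1$ contains no Nickel point of order at most $r+1$.

By density, $D_1$ contains a Nickel point $E$ whose order has the parity of one of the sums occurring in $\mathcal P$. Let $\nu$ be the least such order for this $E$. Then $\nu\ge r+2$. Relabel so that $Y_1$ is the sum containing $X_\nu$.

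Put $k_1=\lfloor\alpha_\nu\rfloor+1$. By Theorem 3(2), $Y_1^{(k_1)}$ is unbounded on the ray $E+i\varepsilon$ as $\varepsilon\downarrow0$.

If $Y_2$ occurs in $\mathcal P$, then its least Nickel order at $E$ is at least $\nu+1$. Since
$$2(k_1+r)+4\le\nu^2+2r+3<(\nu+1)^2,$$
Theorem 3(1) shows that its derivatives up to order $k_1+r$ are bounded on the ray.

The derivatives of $Y_1$ up to order $r_1$ are also bounded there. For $r_1<k\le k_1$, differentiate (20) exactly $k-r_1$ times. The result expresses $S_1Y_1^{(k)}$ as a polynomial, with bounded coefficients, in lower derivatives of $Y_1$ and in derivatives of $Y_2$ of order at most $k_1+r$.

Since $|S_1|\ge c$, induction on $k$ shows that $Y_1^{(k_1)}$ is bounded on the ray. This is a contradiction. ∎

## 7. Analytic continuation of the individual terms

It remains to prove Theorem 2(1), which was not used above. We follow a remark in [TW2]: smoothness implies analyticity once one has a differential equation with regular singular points. Such an equation comes from the regularity and monodromy theorems for the Gauss–Manin connection ([D, II.7], [K, §14]), which we use in the following form.

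> Let $\mathcal R(z,u_1,\dots,u_d)$ be a rational function over $\mathbb C$, and let $\mathcal T$ be a compact $d$-cycle that avoids its poles for all $z$ in some disc. Then $\int_{\mathcal T}\mathcal R\,du_1\cdots du_d$ satisfies a nonzero linear differential equation over $\mathbb C(z)$ whose singular points are all regular, with rational exponents.

For large $z$, sum (7) over $m$, using the evenness of $f_n$ and the identity
$$\sum_{M\in\mathbb Z}e^{iq_1M}t^{|M|}=\frac{1-t^2}{1-2t\cos q_1+t^2},\qquad t=\prod_jx_j,$$
together with its analogue in $N$. This writes $X_n$ as an integral of the stated kind over a fixed torus. The resulting differential equation holds on all of $W$, by analytic continuation.

Consequently, on a half-disc at $E$, the function $X_n$ has a convergent expansion
$$X_n(z)=\sum_{\sigma,j}b_{\sigma,j}\,(z-E)^\sigma\log^j(z-E).$$
The exponents $\sigma$ are rational, bounded below and have a common denominator. The integers $j\ge0$ are bounded.

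Suppose some nonzero term is not holomorphic at $E$. Among such terms, take one with the least $\sigma$, and then with the greatest $j$. For $k>\sigma$, its $k$th derivative is unbounded and dominates the $k$th derivative of the rest of the series.

If $\mathcal N_n(E)=\emptyset$, this contradicts Proposition 8(c). So the expansion is an ordinary power series, and $X_n$ continues analytically across $E$. ∎
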